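\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\ovl}{\overline}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{const}[thm]{Construction}

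\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Rational points on certain surfaces of general type\\ over elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve of positive rank over a number field $k$. We construct smooth surfaces $X \subseteq E \times \PP^2$ with ample canonical class for which $X(k)$ is finite and non-empty. The projection $X \to E$ has reduced fibres and induces an isomorphism on geometric fundamental groups. These are therefore cases of the Bombieri--Lang conjecture which are explained neither by \'etale covers and their Albanese maps nor by multiple fibres over $E$. We also construct a ramified abelian cover $C \to E$, with group $G$, whose $G$-twists have a uniformly bounded number of rational points, and deduce the Bombieri--Lang conjecture over $k$ for the ramified covers $C^r/G$ of $E^r$. All results are unconditional, and there is no restriction on $k$ or on the size of the rank.
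\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be a number field and $X$ a smooth, projective, geometrically integral variety over $k$. The positivity of the canonical class of $X$ is expected to restrict the size of $X(k)$, in the following way.

\begin{conj}[Bombieri--Lang]\label{c:BL}
If $X$ is of general type then $X(k)$ is not Zariski dense in $X$.
\end{conj}

Faltings proved Conjecture~\ref{c:BL} for curves~\cite{Fa83} and for subvarieties of abelian varieties~\cite{Fa94}. The Chevalley--Weil theorem extends the reach of these results to varieties with suitable \'etale covers. A second mechanism was found by Campana~\cite{Ca05}: a fibration over a curve with enough multiple fibres has rational points in only finitely many fibres, as a consequence of the $abc$ conjecture. A proof of the latter has recently been announced~\cite{OAI26}.

We shall be concerned with one of the simplest situations in which neither mechanism is available. Let $E/k$ be an elliptic curve of \textbf{positive rank}, and let $f:X \to E$ be a fibration of a surface of general type with the following properties.
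\begin{enumerate}
\item
The map $f$ induces an isomorphism on geometric fundamental groups.
\item
All fibres of $f$ are reduced.
\item
Some smooth fibre of $f$ has a rational point.
\end{enumerate}
By (1), a connected \'etale cover of $X$ which has a rational point has Albanese variety isogenous to $E$, and on that variety rational points are dense. By (3) and the implicit function theorem, for any finite set of places there are infinitely many fibres over $E(k)$ which have points at all these places. Conjecture~\ref{c:BL} nonetheless predicts that $X(k)$ is not dense.

\begin{question}\label{q:main}
Can Conjecture~\ref{c:BL} be proved for some surface satisfying (1)--(3)?
\end{question}

Earlier work on families over elliptic curves and abelian varieties shows that \textbf{many} fibres have no rational point. Berg and Nakahara~\cite{BN22} proved for certain conic bundles that the soluble fibres do not fill out a coset of a finite index subgroup. Bhakta, Loughran, Rydin Myerson and Nakahara~\cite{BLRN23} obtained, under suitable hypotheses, that they have density zero among the multiples of a point. For ramified covers of abelian varieties one has the Hilbert irreducibility theorem of~\cite{CDJLZ22}. Question~\ref{q:main} asks for non-density, and we know of no earlier example. Our first result answers it over every elliptic curve.

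\begin{thm}[See Theorem~\ref{t:surface}]\label{t:surface-intro}
Let $E$ be an elliptic curve of positive rank over a number field $k$. There exists a smooth ample divisor $X \subseteq E \times \PP^2$ with ample canonical class, such that $X \to E$ satisfies (1)--(3) and all rational points of $X$ lie above the origin. In particular $X(k)$ is finite and non-empty.
\end{thm}

Let us now turn to a well-known consequence of Conjecture~\ref{c:BL}, due to Caporaso, Harris and Mazur.

\begin{conj}[\cite{CHM97}]\label{c:CHM}
The number of $k$-points on a smooth curve of genus $g \geq 2$ is bounded in terms of $k$ and $g$.
\end{conj}

The general bounds available, whether for the twists of one curve~\cite{Si93} or for all curves~\cite{DGH21}, grow exponentially with the Mordell--Weil rank of the Jacobian. Our second result produces families of twists for which there is no such dependence.

\begin{thm}[See Theorem~\ref{t:cover} and Corollaries~\ref{c:twists} and~\ref{c:product}]\label{t:cover-intro}
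Let $E$ be an elliptic curve of positive rank over a number field $k$. There exists a curve $C/k$ of genus at least $2$, with a faithful action of a finite abelian $k$-group $G$ such that $C/G = E$, with the following properties.
\begin{enumerate}
\item
The number of rational points on the twist $C^{\xi}$ is bounded independently of $\xi \in H^1(k,G)$, and is positive for infinitely many $\xi$.
\item
For every $r \geq 2$ the ramified cover $C^r/G$ of $E^r$ is of general type, and its rational points are not Zariski dense.
\end{enumerate}
\end{thm}

For the Bombieri--Lang conjecture for ramified covers of abelian varieties over function fields, see Xie and Yuan~\cite{XY23}. Both of our theorems are derived from the following statement about reductions of Mordell--Weil points.

\begin{thm}[See Theorem~\ref{t:reduction}]\label{t:reduction-intro}
Let $E$ be an elliptic curve over a number field $k$. There exist an odd integer $n$, an abelian extension $L/k$ of odd degree and a finite index subgroup $\Gamma_0 \subseteq E(k)$ with the following property. Every non-zero point of $\Gamma_0$ reduces to a non-zero $n$-torsion point modulo some prime which does not split completely in $L$.
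\end{thm}

The prime necessarily moves with the point. To find it we divide the point as far as possible in the Mordell--Weil lattice, and then follow the $p$-adic logarithms of the denominators of its $p$-power multiples, for a suitable $p$. A limiting value has to be shown to be non-zero, and this is done at the archimedean places, where the N\'eron function is unbounded near the origin.

The idea of choosing an auxiliary prime according to the exact power of a fixed prime dividing an index goes back to Cohn's determination of the square Fibonacci numbers~\cite{Co64}. Primitive divisors of elliptic divisibility sequences which do not split in a given field were studied by Cornelissen and Zahidi~\cite{CZ07}, and reciprocity is used to produce such primes in~\cite{BLRN23}. The $p$-adic behaviour of denominators is familiar from the theory of $p$-adic heights, see~\cite{MST06} and~\cite{Si05}. Pulling back a pencil so as to control which fibres are soluble is a device we take from Poonen~\cite{Po10}. What is new here is a single extension $L$ and a single integer $n$ which serve for all points of $\Gamma_0$, in any rank.

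We should be clear about the scope of these results. Our varieties depend on $k$, we do not control their points over arbitrary finite extensions of $k$, and we do not prove Conjecture~\ref{c:BL} or Conjecture~\ref{c:CHM} in general. We make no use of the $abc$ conjecture. It should provide another route to covers as in Theorem~\ref{t:cover-intro}. Theorems~\ref{t:surface-intro} and~\ref{t:reduction-intro}, on the other hand, rest on the splitting of primes rather than on their multiplicities, and we see no way to deduce them from it.

\section{Preliminaries}

Throughout the paper $k$ is a number field and $E/k$ is an elliptic curve of positive rank with origin $O$. (In rank $0$, Theorem~\ref{t:reduction-intro} holds with $\Gamma_0 = 0$.) We fix an equation
$$ y^2 = x^3 + Ax + B, \qquad A,B \in \OO_k, $$
with discriminant $\Delta$. Reduction always refers to this equation, and a prime is \textbf{good} if it does not divide $\Delta$. For a prime $w$ of $k$ we write $\FF_w$ for the residue field and $\Nm w$ for its cardinality, and we use the letter $w$ also for the normalized valuation.

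For odd $m \geq 1$ let $\psi_m \in \OO_k[x]$ be the $m$-th division polynomial. It has degree $(m^2-1)/2$ and leading coefficient $m$. As a function on $E$ it has simple zeros at the non-zero $m$-torsion points, a pole of order $m^2-1$ at $O$, and no other zeros or poles.

\begin{define}
Let $F$ be a $p$-adic field containing $k$, with normalized valuation $v$. For $O \neq Z \in E(F)$ we set
$$ b_v(Z) = \max\left(0,-\tfrac{1}{2}v(x(Z))\right). $$
Thus $b_v(Z) > 0$ exactly when $Z$ reduces to $O$. The \textbf{denominator} of a non-zero point $Z \in E(k)$ is the ideal $\fb(Z) = \prod_w w^{b_w(Z)}$.
\end{define}

We will need the following standard properties of local heights.

\begin{prop}\label{p:heights}
Let $m \geq 1$ be odd, and let $F$ and $v$ be as above.
\begin{enumerate}
\item
If $Z \in E(F)$ has non-singular reduction and $mZ \neq O$ then
$$ b_v(mZ) = m^2b_v(Z) + v(\psi_m(Z)). $$
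\item
If $b_v(Z) > 0$ and $v(m) = 0$ then $b_v(mZ) = b_v(Z)$.
\item
Given an embedding $k \subseteq \CC$, there is a function $\lambda: E(\CC) \setminus \{O\} \to \RR$ such that $\lambda(Z) - \frac{1}{2}\log|x(Z)|$ has a finite limit as $Z \to O$, and such that
$$ \log|\psi_m(Z)| = m^2\lambda(Z) - \lambda(mZ) + \frac{m^2-1}{12}\log|\Delta| $$
for all odd $m$ and all $Z$ with $mZ \neq O$.
\end{enumerate}
\end{prop}
\begin{proof}
Statements (1) and (3) are contained in~\cite[Theorems VI.1.1 and VI.4.1, Exercise 6.4]{Si94}. For (2), note that $b_v(Z)$ is the valuation of the parameter $-x/y$ of the formal group, and that multiplication by $m$ is an automorphism of this formal group.
\end{proof}

We will also use two theorems of Serre.

\begin{thm}[\cite{Se72}, \S 4.2 and \S 4.5]\label{t:image}
For infinitely many primes $\ell$ there is a basis of $E[\ell]$ for which the image of $\Gal(\ovl{k}/k)$ in $\GL_2(\FF_\ell)$ contains all invertible diagonal matrices.
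\end{thm}

Indeed, if $E_{\ovl{k}}$ has no complex multiplication then every large $\ell$ will do. Otherwise one may take any large $\ell$ which splits in the field of complex multiplication.

\begin{thm}[\cite{Se71}]\label{t:congruence}
Let $\Gamma \subseteq E(k)$ be a subgroup of finite index. There exist a finite set $S$ of primes and neighbourhoods $U_v \subseteq E(k_v)$ of $O$, for $v \in S$, such that any point of $E(k)$ lying in all the $U_v$ belongs to $\Gamma$.
\end{thm}

Let $p$ be an odd prime. We denote by $\log_p:\ovl{\QQ}_p^* \to \ovl{\QQ}_p$ the branch of the logarithm with $\log_p(p) = 0$, and by $\ord_p$ the valuation with $\ord_p(p)=1$. A unit lies in the kernel of $\log_p$ if and only if it is a root of unity. We write $\QQ_{p,a}$ for the subfield of degree $p^a$ of $\QQ(\mu_{p^{a+1}})$.

\begin{define}
The \textbf{$p$-depth} of a prime $w \nmid p$ of $k$ is the positive integer
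$$ d_p(w) = \ord_p\left((\Nm w)^{p-1} - 1\right) = \ord_p(\log_p \Nm w). $$
\end{define}

\begin{lem}\label{l:depth}
Let $w \nmid p$ be a prime with $d_p(w) \leq a$.
\begin{enumerate}
\item
The prime $w$ does not split completely in $k\QQ_{p,a}$.
\item
If $b \geq a$ and $\zeta \in \ovl{\FF}_w^*$ has order $p^b$, then $\zeta$ is not a $p$-th power in $\FF_w(\zeta)$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $q = \Nm w$ and $d = d_p(w)$. The group $\Gal(\QQ_{p,a}/\QQ)$ is the quotient of $(\ZZ/p^{a+1})^*$ by its $(p-1)$-torsion, and the Frobenius at $w$ maps to the class of $q$. This class is non-trivial, which gives (1).

Let $e$ be the order of $q$ modulo $p$. Since $p$ is odd we have $\ord_p(q^{em} - 1) = d + \ord_p(m)$ for all $m \geq 1$. Hence $\FF_w(\zeta)$ has degree $ep^{b-d}$ over $\FF_w$, and the $p$-Sylow subgroup of its multiplicative group has order exactly $p^b$. This subgroup is generated by $\zeta$, which gives (2).
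\end{proof}

\section{Reductions of rational points at non-split primes}

This section is devoted to the proof of Theorem~\ref{t:reduction-intro}. We begin by fixing a lattice $\Gamma$ and a prime $\ell$.

Let $\Gamma \subseteq E(k)$ be a torsion free subgroup of finite index whose elements reduce to $O$ at every prime dividing $\Delta$. Such a subgroup exists because the kernel of reduction is open in the compact group $E(k_v)$. The points of $\Gamma$ have non-singular reduction everywhere, so Proposition~\ref{p:heights}(1) gives an equality of ideals
\begin{equation}\label{e:denominator}
\fb(mZ) = \psi_m(Z)\,\fb(Z)^{m^2}
\end{equation}
for all odd $m \geq 1$ and all non-zero $Z \in \Gamma$.

For an embedding $\sigma: k \to \CC$ let $\lambda_\sigma$ be the function on $E^\sigma(\CC) \setminus \{O\}$ given by Proposition~\ref{p:heights}(3). As $Z \to O$ we have $x(2Z)/x(Z) \to 1/4$, and so $\lambda_\sigma(2Z) - \lambda_\sigma(Z) \to -\log 2$. We may therefore choose a neighbourhood $V_\sigma$ of $O$, containing no point of order $2$, such that
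\begin{equation}\label{e:decrease}
\lambda_\sigma(2Z) < \lambda_\sigma(Z) \qquad \text{for all } O \neq Z \in V_\sigma .
\end{equation}
Let $W$ be a neighbourhood of $0$ in the compact group $\prod_\sigma E^\sigma(\CC)$ such that $W - W \subseteq \prod_\sigma V_\sigma$, and cover this group by finitely many translates of $W$, say $\ell_0$ of them. By the pigeonhole principle, every subgroup of order greater than $\ell_0$ has a non-zero element in $\prod_\sigma V_\sigma$.

We fix a prime $\ell > \max(\ell_0,3)$ which satisfies the conclusion of Theorem~\ref{t:image} and does not divide $[E(k):\Gamma]$.

\subsection{Auxiliary primes}

\begin{define}
A rational prime $p$ is \textbf{admissible} if it is odd, $p \equiv 2 \pmod{\ell}$, and all the primes of $k$ above $p$ are good. For such a $p$ we write
$$ E_p = \prod_{v \mid p} E(\FF_v). $$
\end{define}

We first show that finitely many admissible primes detect all primitive vectors of $\Gamma$.

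\begin{prop}\label{p:auxiliary}
There is a finite set $\cP$ of admissible primes such that every $Z \in \Gamma \setminus \ell\Gamma$ has order divisible by $\ell$ in $E_p$ for some $p \in \cP$.
\end{prop}
\begin{proof}
An element of a finite abelian group which is not divisible by $\ell$ has order divisible by $\ell$, and divisibility of $Z$ by $\ell$ in $E_p$ depends only on the class of $Z$ in the finite group $\Gamma/\ell\Gamma$. It is hence enough to find, for a given $Z \in \Gamma \setminus \ell\Gamma$, an admissible $p$ and a prime $v \mid p$ such that $Z \notin \ell E(\FF_v)$.

Since $\ell \nmid [E(k):\Gamma]$ we have $Z \notin \ell E(k)$. Choose $Z_1 \in E(\ovl{k})$ with $\ell Z_1 = Z$. The cocycle $c(g) = gZ_1 - Z_1$ then has a non-zero class in $H^1(k,E[\ell])$. The group $\Gal(k(E[\ell])/k)$ contains the central element $-1$, so its first cohomology with coefficients in $E[\ell]$ vanishes. By the inflation-restriction sequence there is an $h \in \Gal(\ovl{k}/k(E[\ell]))$ with $c(h) \neq 0$.

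Let $e_1,e_2$ be a basis as in Theorem~\ref{t:image}, ordered so that $c(h) \notin \FF_\ell e_2$. Choose $g \in \Gal(\ovl{k}/k)$ with $ge_1 = e_1$ and $ge_2 = 2e_2$, so that $(g-1)E[\ell] = \FF_\ell e_2$. We have $c(hg) = c(h) + c(g)$. Replacing $g$ by $hg$ if necessary, we may thus assume that $c(g) \notin (g-1)E[\ell]$. This means that $g$ fixes no point of $Z_1 + E[\ell]$.

By Chebotarev's theorem there are infinitely many primes $v$ of degree one whose Frobenius class in $\Gal(k(E[\ell],Z_1)/k)$ is that of $g$. For all but finitely many of them we have $Z \notin \ell E(\FF_v)$, and $\Nm v \equiv \det g = 2 \pmod \ell$ by the Weil pairing. The prime $p = \Nm v$ is admissible as soon as it is large enough.
\end{proof}

\subsection{A non-vanishing statement}

Let $p$ be an admissible prime, and consider the rational function
$$ \varphi_p(Z) = \frac{\psi_p(pZ)}{\psi_p(Z)} $$
on $E$. Since $x(pZ)/x(Z)$ takes the value $p^{-2}$ at $O$, the function $\varphi_p$ is regular at $O$ and $\varphi_p(O) = p^{1-p^2}$. In particular $\log_p\varphi_p(O) = 0$.

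Let $\sigma:k \to \ovl{\QQ}_p$ be an embedding. If $Z \in E^\sigma(\ovl{\QQ}_p)$ has order $\ell$, then neither $Z$ nor $pZ$ reduces to $O$. By Proposition~\ref{p:heights}(1) the number $\psi_p^\sigma(Z)$ is a unit. The same applies to $pZ$, and so $\varphi^\sigma_p(Z)$ is a unit as well.

\begin{define}
Let $\Theta_p = \prod_{\sigma} E^\sigma[\ell]$, where $\sigma$ ranges over all embeddings $k \to \ovl{\QQ}_p$. For $\tau = (\tau_\sigma) \in \Theta_p$ we set
$$ \cL_p(\tau) = \sum_\sigma \log_p \varphi^\sigma_p(\tau_\sigma) \in \ovl{\QQ}_p .$$
\end{define}

\begin{prop}\label{p:non-vanishing}
For every non-zero $\tau \in \Theta_p$ there is a $j \in \{1,\dots,\ell-1\}$ such that $\cL_p(j\tau) \neq 0$.
\end{prop}
\begin{proof}
Let $I$ be the non-empty set of those $\sigma$ for which $\tau_\sigma \neq O$. For $j \in \FF_\ell^*$ put
$$ \Psi(j) = \prod_{\sigma \in I}\psi_p^\sigma(j\tau_\sigma). $$
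Then $\Psi(j)$ is a unit and $\cL_p(j\tau) = \log_p(\Psi(pj)/\Psi(j))$. Suppose that all these logarithms vanish. Then $\Psi(pj)/\Psi(j)$ is a root of unity for every $j$.

Choose a field isomorphism $\ovl{\QQ}_p \cong \CC$. The $\sigma$ now become the complex embeddings of $k$, and we have $|\Psi(pj)| = |\Psi(j)|$. Put
$$ H(j) = \sum_{\sigma \in I}\lambda_\sigma(j\tau_\sigma), \qquad \delta(j) = H(pj) - H(j). $$
By Proposition~\ref{p:heights}(3), the difference between $\log|\Psi(j)|$ and $p^2H(j) - H(pj)$ does not depend on $j$. It follows that
$$ p^2\delta(j) = \delta(pj) \qquad \text{for all } j \in \FF_\ell^*. $$
Applying this to a $j$ for which $|\delta(j)|$ is maximal, we see that $\delta$ vanishes identically.

On the other hand, $\tau$ generates a subgroup of order $\ell > \ell_0$ in $\prod_\sigma E^\sigma(\CC)$. There is hence a $j \in \FF_\ell^*$ with $j\tau_\sigma \in V_\sigma$ for all $\sigma$. Since $p \equiv 2 \pmod \ell$, inequality~\eqref{e:decrease} gives $\delta(j) = H(2j) - H(j) < 0$, a contradiction.
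\end{proof}

\subsection{The reduction theorem}

Let $p$ be admissible and let $Q \in \Gamma$ be a point whose image in $E_p$ is killed by $\ell$. Since $p \neq \ell$, for every $\sigma:k \to \ovl{\QQ}_p$ we may write uniquely
$$ \sigma(Q) = \tau_\sigma + Y_\sigma, $$
where $\tau_\sigma \in E^\sigma[\ell]$ and $Y_\sigma$ reduces to $O$. We denote the resulting element of $\Theta_p$ by $\tau(Q)$. The map $Q \mapsto \tau(Q)$ is additive, and $\tau(Q) = 0$ if and only if the image of $Q$ in $E_p$ is zero.

We now convert the non-vanishing of $\cL_p$ into the existence of primes of small depth.

\begin{prop}\label{p:primes}
Let $p$ be an admissible prime. The following holds for every sufficiently large integer $a$. Let $Q \in \Gamma$ be a point whose image in $E_p$ is killed by $\ell$, and assume that $\cL_p(\tau(Q)) \neq 0$. Then for every $t \geq a$ divisible by $\ell-1$ there is a good prime $w \nmid p$, with $d_p(w) \leq a$, modulo which $Q$ has order $p^{t+1}$ or $p^{t+2}$.
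\end{prop}
\begin{proof}
Let us first say how large $a$ should be. The set $\Theta_p$ is finite, so there is an integer $a_0$ such that all non-zero values of $\cL_p$ satisfy $\ord_p\cL_p(\tau) \leq a_0$. Let $F \subseteq \ovl{\QQ}_p$ be a finite extension of $\QQ_p$ over which all the $E^\sigma$ and their $\ell$-torsion points are defined. The kernel of reduction in $E^\sigma(F)$ is a pro-$p$ group, so that $p^tY \to O$ as $t \to \infty$, uniformly for $Y$ in this kernel. Moreover, $\log_p\varphi_p^\sigma$ is continuous at every point of $E^\sigma[\ell]$. There is hence an $a_1$ such that
\begin{equation}\label{e:close}
\ord_p\Big(\sum_\sigma \log_p\varphi_p^\sigma(\tau_\sigma + p^tY_\sigma) - \cL_p(\tau)\Big) > a_0
\end{equation}
for all $t \geq a_1$, all $\tau \in \Theta_p$ and all $Y_\sigma \in E^\sigma(F)$ reducing to $O$. We claim that any $a \geq \max(a_0,a_1,1)$ will do.

Let $Q$ and $t$ be as in the statement. Since $\cL_p(0) = 0$ the point $Q$ is non-zero, and so has infinite order. As $p^t \equiv 1 \pmod \ell$ we have $\sigma(p^tQ) = \tau_\sigma + p^tY_\sigma$, and~\eqref{e:close} yields
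\begin{equation}\label{e:large}
\ord_p\left(\log_p \Nm_{k/\QQ}\varphi_p(p^tQ)\right) \leq a .
\end{equation}

We now compute the same logarithm globally. For $i \geq 0$ set
$$ \beta_i = \log_p \Nm\fb(p^iQ), \qquad \gamma_i = \beta_{i+1} - \beta_i. $$
Taking norms in~\eqref{e:denominator} and using $\log_p(-1) = 0$ we get
$$ \log_p\Nm_{k/\QQ}\psi_p(p^iQ) = \beta_{i+1} - p^2\beta_i. $$
Subtracting the case $i=t$ from the case $i=t+1$ gives
$$ \log_p \Nm_{k/\QQ}\varphi_p(p^tQ) = \gamma_{t+1} - p^2\gamma_t. $$
By~\eqref{e:large} we conclude that $\ord_p\gamma_i \leq a$ for some $i \in \{t,t+1\}$. On the other hand
$$ \gamma_i = \sum_{w}\left(b_w(p^{i+1}Q) - b_w(p^iQ)\right)\log_p\Nm w. $$
The primes above $p$ contribute nothing to this sum, since $\log_p(p) = 0$. By Proposition~\ref{p:heights}(2), neither do the other primes at which $p^iQ$ reduces to $O$, and these include all the primes dividing $\Delta$. What remains is an integral linear combination of the numbers $\log_p\Nm w$, where $w \nmid p$ runs over the good primes modulo which $Q$ has order exactly $p^{i+1}$. Since $\ord_p\gamma_i \leq a$, one of these primes has $d_p(w) \leq a$.
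\end{proof}

We can now prove the main result of this section. By Lemma~\ref{l:depth}(1) it implies Theorem~\ref{t:reduction-intro}, with $n = \prod_{p \in \cP}p^{a'}$ and with $L$ the compositum of the fields $k\QQ_{p,a}$.

\begin{thm}\label{t:reduction}
There exist a finite set $\cP$ of odd primes, integers $0 < a < a'$ and a torsion free subgroup $\Gamma_0 \subseteq E(k)$ of finite index with the following property. For every non-zero $R \in \Gamma_0$ there are a $p \in \cP$ and a good prime $w \nmid p$ such that
\begin{enumerate}
\item
$d_p(w) \leq a$, and
\item
the order of $R$ modulo $w$ is $p^b$ for some $a < b \leq a'$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\cP$ be as in Proposition~\ref{p:auxiliary}, and let $a$ be large enough for Proposition~\ref{p:primes} to hold for all $p \in \cP$. Set
$$ a' = a + \ell, \qquad M = (\ell-1)!\prod_{p \in \cP}|E_p|, \qquad \Gamma_0 = M\Gamma. $$
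Let $R \in \Gamma_0$ be non-zero. Write $R = mZ$ with $Z$ a primitive vector of the lattice $\Gamma$, so that $M$ divides $m$. Since $Z \notin \ell\Gamma$, there is a $p \in \cP$ for which the order $e$ of $Z$ in $E_p$ is divisible by $\ell$. The point $(e/\ell)Z$ has order exactly $\ell$ in $E_p$, and hence $\tau((e/\ell)Z) \neq 0$. By Proposition~\ref{p:non-vanishing} we may choose $1 \leq j \leq \ell - 1$ such that the point
$$ Q = j(e/\ell)Z $$
satisfies $\cL_p(\tau(Q)) \neq 0$. The integer $je/\ell$ divides $M$, so $R = m'Q$ for some non-zero integer $m'$.

Let $s = \ord_p(m')$ and let $t$ be the multiple of $\ell-1$ with
$$ s + a \leq t \leq s + a + \ell - 2. $$
Proposition~\ref{p:primes} provides a good prime $w \nmid p$ with $d_p(w) \leq a$, modulo which $Q$ has order $p^{t+1}$ or $p^{t+2}$. The order of $R$ modulo $w$ is then $p^b$, with $b = t+1-s$ or $b = t+2-s$. In both cases $a < b \leq a'$.
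\end{proof}

\begin{rem}\label{r:avoid}
The conclusion of Theorem~\ref{t:reduction} persists if $\Gamma_0$ is replaced by a subgroup of finite index. Given a finite set $S$ of primes, we may in particular assume that $\Gamma_0$ reduces to $O$ at all the primes of $S$. The prime $w$ then never belongs to $S$.
\end{rem}

\section{Rational points}

In this section we fix $\cP,a,a'$ and $\Gamma_0$ as in Theorem~\ref{t:reduction}.

\subsection{Surfaces with a single soluble fibre}

We shall establish the following more precise form of Theorem~\ref{t:surface-intro}.

\begin{thm}\label{t:surface}
There exists an odd integer $D \geq 5$ such that for every smooth plane curve $C_0/k$ of degree $D$ there is a smooth ample divisor $X \subseteq E \times \PP^2$ with the following properties.
\begin{enumerate}
\item
The canonical class of $X$ is ample. The projection $X \to E$ has reduced fibres and induces an isomorphism on geometric fundamental groups.
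\item
The fibre $X_O$ is isomorphic to $C_0$.
\item
For every non-zero $R \in E(k)$ there is a prime $v$ with $X_R(k_v) = \emptyset$.
\end{enumerate}
In particular $X(k) = X_O(k)$ is finite.
\end{thm}

To obtain Theorem~\ref{t:surface-intro} one takes for $C_0$ any curve with a rational point, for instance the Fermat curve of degree $D$. Our surface will degenerate above the torsion points of $E$ into the following configuration of lines.

\begin{const}\label{c:lines}
Let $S$ and $(U_v)_{v \in S}$ be given by Theorem~\ref{t:congruence} for the subgroup $\Gamma_0$. Let $L$ be the compositum of the fields $k\QQ_{p,a}$ for $p \in \cP$ and of $k\QQ_{3,m}$. We take $m$ so large that $D = [L:k]$ is at least $5$ and no prime of $S$ splits completely in $L$. This is possible because each $k_v(\mu_3)$ contains only finitely many roots of unity. The extension $L/k$ is abelian and $D$ is odd.

Choose $\theta \in \OO_L$ with $L = k(\theta)$, let $\theta_1,\dots,\theta_D$ be its conjugates over $k$, and set
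$$ \Phi(x_0,x_1,x_2) = \prod_{i=1}^{D}(x_0 + \theta_ix_1 + \theta_i^2x_2) \in \OO_k[x_0,x_1,x_2]. $$
We will call a prime of $k$ \textbf{non-split} if it does not split completely in $L$. Let $S'$ be the union of $S$ with the set of non-split primes dividing the discriminant of $\theta$. It is a finite set of non-split primes.
\end{const}

\begin{lem}\label{l:anisotropic}
Let $v$ be a non-split prime. Then $v(\Phi(\bx))$ is bounded as $\bx$ ranges over the primitive vectors of $\OO_v^3$. If $v \notin S'$ then $v(\Phi(\bx)) = 0$ for all such $\bx$.
\end{lem}
\begin{proof}
The curve $\Phi = 0$ is a union of $D$ lines, permuted simply transitively by $\Gal(L/k)$. By the Vandermonde determinant no three of them are concurrent. The decomposition group at $v$ is non-trivial of odd order, and so has at least three elements. A $k_v$-point on one of the lines would therefore lie on three of them. Hence $\Phi$ has no non-trivial zero over $k_v$, and the first claim follows by compactness.

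If $v \notin S'$ then $v$ is unramified in $L$ and the $\theta_i$ remain distinct modulo a prime above $v$. The same argument, applied to the Frobenius, shows that $\Phi$ has no non-trivial zero over $\FF_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:surface}]
After a general linear change of coordinates over $k$, we may assume that $C_0$ meets the curve $\Phi = 0$ transversely in $D^2$ distinct points. Let $F \in \OO_k[x_0,x_1,x_2]$ be a form defining $C_0$. Let $Y$ be the blow-up of $\PP^2$ at these points, and let $Y \to \PP^1$ be the morphism $\Phi/F$. The surface $Y$ is smooth, and the fibres are the members of the pencil spanned by $\Phi$ and $F$. Every member is smooth at the base points and each of its components contains a base point, so all fibres are reduced. The fibre above $\infty$ is the smooth curve $C_0$.

Set $n = \prod_{p \in \cP}p^{a'}$. For a non-zero $c \in \OO_k$, let $X$ be the pullback of $Y$ along $c\psi_n: E \to \PP^1$. Thus $X$ is the divisor in $E \times \PP^2$ whose fibre above $R \neq O$ is given by
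\begin{equation}\label{e:surface}
\Phi(x_0,x_1,x_2) = c\,\psi_n(R)\,F(x_0,x_1,x_2),
\end{equation}
and whose fibre above $O$ is $C_0$. This gives (2).

The map $Y \to \PP^1$ has finitely many critical values, and $\infty$ is not one of them. The map $\psi_n$ has finitely many critical values, and $0$ is not one of them. For all but finitely many $c$, the maps $Y \to \PP^1$ and $c\psi_n$ therefore have no common critical value, and $X$ is smooth. Now $X$ is the zero locus of a section of the ample line bundle $\OO_E((n^2-1)O) \boxtimes \OO(D)$. By the Lefschetz hyperplane theorem $X_{\ovl{k}}$ is connected and
$$ \pi_1(X_{\ovl{k}}) \cong \pi_1(E_{\ovl{k}} \times \PP^2) \cong \pi_1(E_{\ovl{k}}). $$
By adjunction the canonical bundle of $X$ is the restriction of $\OO_E((n^2-1)O) \boxtimes \OO(D-3)$, which is ample. This gives (1).

We shall now show that (3) holds provided $v(c)$ is large enough for every $v \in S'$, a condition satisfied by infinitely many $c$. Let $R \in E(k)$ be non-zero and suppose that $X_R(k_v) \neq \emptyset$ for all primes $v$. Represent a $k_v$-point by a primitive vector $\bx_v \in \OO_v^3$. Since $F(\bx_v) \in \OO_v$, equation~\eqref{e:surface} gives
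\begin{equation}\label{e:bound}
v(\psi_n(R)) \leq v(\Phi(\bx_v)) - v(c).
\end{equation}

Suppose first that $v \in S'$. By Lemma~\ref{l:anisotropic} the term $v(\Phi(\bx_v))$ is bounded independently of $c$ and $R$. As $\psi_n \in \OO_k[x]$, we also have
$$ v(\psi_n(R)) \geq \frac{n^2-1}{2}\min(0,v(x(R))). $$
Hence, once $v(c)$ exceeds a bound independent of $R$, inequality~\eqref{e:bound} forces $R$ to reduce to $O$ at $v$, and to lie in $U_v$ if $v \in S$. It follows that $R \in \Gamma_0$.

Let $p$ and $w$ be given by Theorem~\ref{t:reduction}. By Lemma~\ref{l:depth}(1) the prime $w$ is non-split. Since $R$ does not reduce to $O$ at $w$ we have $w \notin S'$, and so~\eqref{e:bound} and Lemma~\ref{l:anisotropic} give $w(\psi_n(R)) \leq 0$. But $nR$ is non-zero and reduces to $O$ at $w$, so Proposition~\ref{p:heights}(1) gives
$$ w(\psi_n(R)) = b_w(nR) > 0. $$
This contradiction proves (3). Finally, $C_0$ has genus at least $6$, and so $X(k) = X_O(k)$ is finite by~\cite{Fa83}.
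\end{proof}

\begin{rem}
Assume that $C_0(k) \neq \emptyset$. The map $X \to E$ is smooth along $X_O$, so for any finite set of places there is a finite index subgroup of $E(k)$ above which all fibres have points at these places. Thus every fibre but one is locally insoluble, although no finite set of places accounts for this.
\end{rem}

\subsection{Twists and ramified covers of abelian varieties}

Let $G$ be a finite abelian group scheme over $k$, acting faithfully on a smooth, projective, geometrically connected curve $C$ with $C/G = E$. If $Q \in E(k)$ is not a branch point then the fibre $C_Q$ is a $G$-torsor, and so has a class $[C_Q] \in H^1(k,G)$. For $\xi \in H^1(k,G)$, the twist $C^\xi$ has a rational point above $Q$ if and only if $[C_Q] = \xi$. Both parts of Theorem~\ref{t:cover-intro} will follow from the next statement.

\begin{thm}\label{t:cover}
There exist $G$ and $C$ as above, with $C$ of genus at least $2$, and a dense open subset $E^\circ \subseteq E$ containing no branch point, such that the map
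$$ E^\circ(k) \to H^1(k,G), \qquad Q \mapsto [C_Q] $$
is injective.
\end{thm}

\begin{const}\label{c:functions}
Let $\mathcal{T} \subseteq E(\ovl{k})$ be the finite set of points whose order is $p^b$ for some $p \in \cP$ and some $a < b \leq a'$. For $T \in \mathcal{T}$ of order $p^b$ we write $p_T = p$, choose a root of unity $\zeta_T$ of order $p^b$, and set $k_T = k(T,\zeta_T)$. Translation by $T$ is an automorphism of order $p^b$ of the function field $k_T(E)$ which fixes $\zeta_T$. By Hilbert's Theorem 90 there is an $f_T \in k_T(E)^*$ such that
\begin{equation}\label{e:eigen}
f_T(Z + T) = \zeta_Tf_T(Z).
\end{equation}
Since $E(k)$ is infinite we may choose a translate $f'_T(Z) = f_T(Z + P_T)$, with $P_T \in E(k)$, whose divisor is disjoint from that of $f_T$. It satisfies~\eqref{e:eigen} as well. Let $E^\circ \subseteq E$ be a dense open subset, defined over $k$, on which all the $f_T$ and $f'_T$ are invertible.

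Let $S_1$ be a finite set of primes of $k$, containing those dividing $\Delta$, with the following property. For every $T$ and every prime $\fw$ of $k_T$ not above $S_1$, the divisors of $f_T$ and $f'_T$ on the smooth model of $E$ over $\OO_{\fw}$ are horizontal and have disjoint supports. Using Remark~\ref{r:avoid} we shrink $\Gamma_0$ so that the prime of Theorem~\ref{t:reduction} never lies in $S_1$.
\end{const}

\begin{prop}\label{p:separate}
Let $Q,Q' \in E^\circ(k)$ be distinct points with $Q - Q' \in \Gamma_0$. There exist $T \in \mathcal{T}$ and $f \in \{f_T,f'_T\}$ such that $f(Q)/f(Q')$ is not a $p_T$-th power in $k_T$.
\end{prop}
\begin{proof}
Let $p,w$ and $b$ be given by Theorem~\ref{t:reduction} for $R = Q - Q'$. As $w$ is good and $w \nmid p$, the reduction of $R$ lifts to a point $T \in E(k_w)$ of order $p^b$. Choose an embedding $\ovl{k} \subseteq \ovl{k}_w$. It identifies $T$ with an element of $\mathcal{T}$, and determines a prime $\fw$ of $k_T$. Since $T$ is defined over $k_w$, the residue field of $\fw$ is $\FF_w(\ovl{\zeta}_T)$, where the reduction $\ovl{\zeta}_T$ of $\zeta_T$ has order $p^b$.

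Since $w \notin S_1$, at least one function $f \in \{f_T,f'_T\}$ is regular and invertible at the reduction of $Q'$ on the smooth model over $\OO_\fw$. By~\eqref{e:eigen} it is also regular and invertible at the reduction of $Q' + T$, which is the reduction of $Q$. Hence $f(Q)$ and $f(Q')$ are units at $\fw$ and
$$ f(Q) \equiv f(Q'+T) = \zeta_Tf(Q') \pmod{\fw}. $$
By Lemma~\ref{l:depth}(2) the quotient $f(Q)/f(Q')$ is not a $p$-th power modulo $\fw$, and so it is not a $p$-th power in $k_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cover}]
For $T \in \mathcal{T}$ and $f \in \{f_T,f'_T\}$, the equation $z^{p_T} = f$ defines a $\mu_{p_T}$-torsor over $E^\circ_{k_T}$. Its Weil restriction along $E^\circ_{k_T} \to E^\circ$ is a torsor over $E^\circ$ under $R_{k_T/k}\mu_{p_T}$. By Shapiro's lemma, the class of its fibre at $Q \in E^\circ(k)$ is the class of $f(Q)$ in $k_T^*/(k_T^*)^{p_T}$.

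Choose an integer $M' \geq 1$ with $M'E(k) \subseteq \Gamma_0$. Multiplication by $M'$ is an $E[M']$-torsor over $E$, and its fibres at $Q,Q' \in E(k)$ are isomorphic only if $Q - Q' \in M'E(k)$. Let $V \to E^\circ$ be the fibre product of this torsor with all the preceding ones. It is a torsor under a finite abelian $k$-group $G'$, and by Proposition~\ref{p:separate} the map $Q \mapsto [V_Q]$ is injective on $E^\circ(k)$.

Twisting $V$ translates this map by a constant, so we may assume that $V$ has a rational point. The connected component $C^\circ$ containing this point is geometrically connected. It is a torsor over $E^\circ$ under its stabilizer $G \subseteq G'$, and $V$ is obtained from $C^\circ$ by extension of the structure group. Hence $[C^\circ_Q] \in H^1(k,G)$ maps to $[V_Q] \in H^1(k,G')$, and the map $Q \mapsto [C^\circ_Q]$ is injective too.

Let $C$ be the smooth compactification of $C^\circ$. If $C \to E$ were unramified then the classes $[C_Q]$ would be finite in number by the Chevalley--Weil theorem, which is impossible since $E^\circ(k)$ is infinite. By the Riemann--Hurwitz formula $C$ has genus at least $2$.
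\end{proof}

\begin{cor}\label{c:twists}
For every $\xi \in H^1(k,G)$ we have
$$ \#C^\xi(k) \leq \#G(\ovl{k}) \cdot \left(1 + \#(E \setminus E^\circ)(k)\right), $$
and $C^\xi(k) \neq \emptyset$ for infinitely many $\xi$.
\end{cor}
\begin{proof}
The map $C^\xi \to E$ has degree $\#G(\ovl{k})$, and by Theorem~\ref{t:cover} the image of $C^\xi(k)$ contains at most one point of $E^\circ(k)$. The classes $[C_Q]$ for $Q \in E^\circ(k)$ give infinitely many twists with a rational point.
\end{proof}

\begin{cor}\label{c:product}
Let $r \geq 2$, let $Y_r = C^r/G$ be the quotient by the diagonal action, and let $\widetilde{Y}_r$ be a resolution of singularities of $Y_r$. Then $\widetilde{Y}_r$ is of general type. Every rational point of $Y_r$ above $(E^\circ)^r$ lies above a point of the form $(Q,\dots,Q)$. In particular $\widetilde{Y}_r(k)$ is not Zariski dense, although $E^r(k)$ is dense in $E^r$.
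\end{cor}
\begin{proof}
Above $(E^\circ)^r$ the map $C^r \to Y_r$ is a $G$-torsor. A rational point of $Y_r$ above $(Q_1,\dots,Q_r) \in (E^\circ)^r$ therefore lifts to $(C^\xi)^r$ for some $\xi$. Then $[C_{Q_i}] = \xi$ for all $i$, and the $Q_i$ coincide by Theorem~\ref{t:cover}.

To see that $\widetilde{Y}_r$ is of general type we work over $\ovl{k}$. Let $P \in E$ be a branch point of $C \to E$, with inertia group $I \subseteq G$, and consider the ample divisor $H = \sum_i \pr_i^*P$ on $E^r$. The finite cover $Y_r \to E^r$ is Galois with group $G^r/G$. Since $r \geq 2$, each factor of $G^r$ injects into this quotient, and so the inertia group along every component of $H$ is isomorphic to $I \neq 0$.

Let $\pi:\widetilde{Y}_r \to E^r$ be the induced map. The canonical class of $\widetilde{Y}_r$ is represented by the effective ramification divisor $K$ of $\pi$. A component of $\pi^*H$ is either contracted by $\pi$, or dominates a component of $H$ and is ramified. In both cases it lies in the support of $K$. Hence $mK - \pi^*H$ is effective for large $m$. As $\pi^*H$ is big, so is $K$.
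\end{proof}

Our argument uses that the origin is a \textbf{divisor} on $E$, so that the primes at which a point reduces to $O$ are governed by the single identity~\eqref{e:denominator}. This leaves the following open.

\begin{question}
Does Theorem~\ref{t:reduction-intro} hold for geometrically simple abelian varieties of dimension at least $2$, if the non-zero $n$-torsion is replaced by a suitable divisor not containing the origin?
\end{question}

\end{document}
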